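\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{rk}[defn]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\lam}{\lambda_{\operatorname{ALE}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Orbifold singularities along the Ricci flow]{Instability of spherical and cylindrical orbifold singularities along the Ricci flow}
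\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a singular spherical orbifold is never a tangent flow at a finite-time singularity of a Ricci flow on a closed $4$-manifold. We also show that the rescaled flow cannot converge to a singular quotient of $\Sp^3\times\RR$, nor to a quotient of $\Sp^2\times\RR^2$ with a singular point of order two. This follows from a description of noncollapsed Ricci flows near an orbifold point of their limit. At every time they bubble off a tree of Ricci-flat ALE spaces, and the renormalized volume of the outermost bubble changes at a rate dictated by the curvature at the orbifold point. We assume no curvature bound, no symmetry, and nothing about the bubbles.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By Bamler's theory \cite{Bam1,Bam2}, a finite-time singularity of the Ricci flow on a closed $4$-manifold is modeled on gradient shrinking solitons, its tangent flows. These may be orbifolds with isolated singular points, and a surgery procedure needs to know which orbifolds really occur. The first candidates are the quotients of the round sphere and of the round cylinders, such as the suspension of $\mathbb{RP}^3$.

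Deruelle and Ozuch \cite{DO3} conjectured that these orbifolds cannot form by bubbling off Ricci-flat ALE metrics. In \cite[Section 1.4]{DO3} they ask two questions. Can singular spherical and cylindrical orbifolds be excluded as finite-time singularity models? Does a Ricci flow approaching an orbifold soliton always bubble off Ricci-flat ALE metrics? We answer the second question for noncollapsed flows, and the first one for the quotients of $\Sp^4$ and $\Sp^3\times\RR$.

\subsection*{Orbifold singularity models}

We say that the rescaled flow \emph{converges} to a soliton $X$ at a point of the singular time if every tangent flow at that point is isometric to $X$.

\begin{theo}[Spherical and cylindrical orbifolds]\label{main}
Let $(M^4,g(t))_{t\in[0,T)}$, $T<\infty$, be a Ricci flow on a closed manifold. At any point of the singular time:
\begin{enumerate}
\item no tangent flow is a singular quotient of the round $\Sp^4$;
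\item the rescaled flow does not converge to a singular quotient of $\Sp^3\times\RR$;
\item the rescaled flow does not converge to a quotient of $\Sp^2\times\RR^2$ having a singular point of order two.
\end{enumerate}
\end{theo}

Two limitations should be pointed out. In (2) and (3) we exclude convergence, and not merely convergence along a sequence. The two notions agree for smooth quotients of cylinders \cite{LW,CM,LZ}, but we do not prove this for singular ones. Also, we do not treat the quotients of $\Sp^2\times\RR^2$ whose singular points all have order at least three.

Theorem \ref{main} comes from a pointwise obstruction. We view the Weyl tensor $W$ as an operator on $2$-forms, with the convention that the curvature operator of the unit sphere is the identity.

\begin{theo}[Obstruction at a singular point]\label{obst}
Assume that the rescaled flow converges to an orbifold soliton $X$ with $\Ric+\nabla^2f=\frac12g$, and let $p$ be a singular point of $X$.
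\begin{enumerate}
\item If $W(p)=0$, then $R(p)\geq3$.
\item If $p$ has order two, then $R(p)-6\lambda_{\min}(W(p))\geq3$.
\end{enumerate}
\end{theo}

Singular tangent flows were previously excluded under additional assumptions on the flow. This is the case on compact K\"ahler surfaces, where singularities are of Type I \cite{CCHZ,XZ}. For flows with bounded scalar curvature, Bamler--Zhang \cite{BZ} and Simon \cite{Sim} showed that at worst orbifold points form, and a recent preprint of OpenAI \cite{OAI1} shows that no singularity forms at all. Neither assumption is made here, and the scalar curvature blows up in all the cases of Theorem \ref{main}. Orbifolds do occur among blow-up limits which are not tangent flows \cite{App}.

\subsection*{The evolution of the bubbles}

Throughout, $\Gamma\subset SO(4)$ is a nontrivial finite group acting freely on $\Sp^3$.

\begin{defn}\label{degen}
A sequence of Ricci flows $(M_i^4,g_i(t))_{t\in I}$ on closed manifolds, $I$ an open interval, \emph{degenerates to an orbifold point $p$ with group $\Gamma$} if:
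\begin{enumerate}
\item Perelman's entropy $\mu(g_i(t),\tau)$ is bounded below, uniformly in $i$, $t\in I$ and $\tau\in(0,1]$;
\item there are a smooth $\Gamma$-invariant Ricci flow $(g(t))_{t\in I}$ on a ball $B\subset\RR^4$ centered at $p=0$, and embeddings $\psi_i$ into $M_i$ of open sets exhausting $(B\setminus\{p\})/\Gamma$, such that $\psi_i^*g_i(t)\to g(t)$ smoothly on compact subsets of space-time.
\end{enumerate}
\end{defn}

\begin{theo}[Evolution of the bubbles]\label{law}
In the setting of Definition \ref{degen}, let $J=[a,b]\subset I$.
\begin{enumerate}
\item For any times $t_i\in J$, a subsequence of $(M_i,g_i(t_i))$ bubbles off at $p$ a finite tree of nonflat Ricci-flat ALE orbifolds. At the scale of each bubble, the flows converge to the static flow.
\item Let $v_i(t)>0$ be minus the renormalized volume of the outermost bubble, measured with $g_i(t)$ (see Section \ref{sec-v}). Along a subsequence, uniformly for $t\in J$,
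\begin{equation}\label{eq-law}
\log\frac{v_i(t)}{v_i(a)}\longrightarrow\int_a^t\Big(-\frac23R(p,s)+\beta(s)\Big)ds,\qquad|\beta(s)|\leq C|W(p,s)|.
\end{equation}
If $|\Gamma|=2$, then $4\lambda_{\min}(W(p,s))\leq\beta(s)\leq4\lambda_{\max}(W(p,s))$.
\end{enumerate}
\end{theo}

For hyperk\"ahler bubbles, the expected evolution was derived in \cite{DO3} from the obstructions of Biquard \cite{Biq}, and it was realized there by gluing, following Brendle--Kapouleas \cite{BK}. Theorem \ref{law} shows that \emph{every} degenerating flow obeys such a law, with bubbles which need not be K\"ahler, stable, integrable or smooth. For obstructions in the Einstein case see \cite{Biq,Ozu}, and for progress towards (1) in the spin case see \cite{LO}.

\subsection*{The functional $\lam$ along a neck}

We cut the bubble off, complete it by an almost Ricci-flat end, and follow the ALE version $\lam$ of Perelman's functional \cite{DO1,DO2}. Its monotonicity bounds the Ricci curvature of the bubble in space-time $L^2$. An inequality of \L ojasiewicz type for bubble trees \cite{OAI2} then shows that the bubble does not change its size by itself, and a Pohozaev identity computes the effect of the ambient curvature.

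Several devices appear in \cite{OAI1} for bounded scalar curvature: attaching an end at a large fixed multiple of the bubble scale, comparing the variation of a renormalized functional with the Ricci energy, removing the slowest mode on a neck by the Bianchi identity, and using a maximal function in time. There are two new difficulties here. First, nothing is known a priori about the region enclosed by the neck, and we need a monotonicity formula which only sees the neck. Second, the ambient curvature is no longer an error term, and has to be tracked exactly.

We use two recent preprints as black boxes: the inequality of \cite{OAI2}, and, only for the statements about order two, the classification \cite{Two}.

\subsection*{Outline of paper}

Section \ref{sec1} contains the definitions and the results we quote. Section \ref{sec2} proves decay estimates and a monotonicity formula on necks. In Section \ref{sec3}, we extract bubble trees at the times where the scalar curvature is small. In Section \ref{sec4}, we prove \eqref{eq-law} when all times are of this kind and the scale of the bubble varies by a bounded factor. Section \ref{sec5} removes these two assumptions and proves the main theorems. The Appendix constructs charts and almost Ricci-flat ends.

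\section{Necks, ALE spaces and the functional $\lam$}\label{sec1}

\subsection{First definitions}

We write $g_e$ for the Euclidean metric, $\omega$ for the volume of $\Sp^3/\Gamma$, and $G=\Ric-\frac12Rg$. Tensors on $\RR^4/\Gamma$ are identified with their lifts. We often use that $\Gamma$ fixes no nonzero vector. For a tensor $T$ on a region with a radius function $r$, the notation $T=O(w)$ means $r^k|\nabla^kT|\leq C_kw$ for all $k$. Only finitely many $k$ matter. We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ if also $B\lesssim A$.

\begin{defn}
A \emph{$\delta$-neck of radius $a$ at time $t$} in a Ricci flow is an embedding $\varphi$ of $\{\delta<|x|<\delta^{-1}\}/\Gamma$ such that $a^{-2}\varphi^*g(t+a^2s)$ is $\delta$-close to $g_e$ in $C^{[1/\delta]}$ for all $|s|\leq\delta^{-1}$. A \emph{chain} is a sequence of $\delta$-necks at one time, of radii $a,a/2,a/4,\dots$, the unit sphere of each lying in the part $\{\frac14<|x|<1\}$ of the previous one. The flow \emph{has a neck on $[a,b]$} during a time interval if at each time there is a chain whose radii range from at least $b$ to at most $a$, and the outermost necks at nearby times overlap.
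\end{defn}

Overlapping necks differ by a map close to an isometry of the cone. A partition of unity thus gives a function $r(x,t)$ which, on each neck of radius $a$, is close to $a|x|$ in the scale-invariant $C^2$ norm of space-time. We fix $\delta$ so small that the results of Section \ref{sec2} hold for $2\delta$-necks. They then also apply to limits.

In the setting of Definition \ref{degen}, fix a compact interval $J\subset I$. Choose $r_0$ so that the orbifold flow has $\frac\delta2$-necks around $p$ of all radii $\leq r_0$, at all times near $J$. For large $i$, let $\eps_i(t)$ be the smallest radius reached in $M_i$ by a chain at time $t$ starting from the neck of radius $r_0$. Since $M_i$ is smooth and $\Gamma$ is nontrivial, $\inf_J\eps_i>0$. Clearly $\sup_J\eps_i\to0$. By the maximum principle, $R\geq-C$ on $M_i$ at times near $J$.

The next lemma goes back to \cite{BKN,Ban}. We recall its proof in the Appendix.

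\begin{lemma}[Charts]\label{chart}
Suppose that a metric is close to flat on each annulus of a chain and that $r^2\Rm=O(e(r))$, with $e(2r)\asymp e(r)$. Then the chain has a chart with $|x|\asymp r$ in which $g-g_e=O(e)$. On an annulus of radius $r$, two such charts differ by an orthogonal map up to a relative error $O(e)$.
\end{lemma}

\subsection{Limits of Ricci flows}

\begin{theo}[Bamler \cite{Bam1,Bam2}]\label{bamler}
A sequence of pointed Ricci flows on closed $4$-manifolds, with entropy bounded below on longer and longer time intervals and scales, has an $\mathbb F$-convergent subsequence. The convergence is smooth on the regular part of the limit.
\begin{enumerate}
\item Tangent flows of such limits, and tangent flows at a finite singular time, are shrinking soliton orbifolds with isolated singular points.
\item If $\iint|\Ric|^2d\nu_t\,dt\to0$ on compact time intervals, where $\nu_t$ is the conjugate heat kernel of the base point, then the limit is the static flow on a complete Ricci-flat orbifold with isolated singular points.
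\end{enumerate}
\end{theo}

In (2), \cite[Theorem 2.16]{Bam2} provides a static Ricci-flat singular space. By (1), its tangent cones are flat cones. So its singular points are isolated and surrounded by necks of all small radii. The curvature is bounded near them by Proposition \ref{neck} below, and they are orbifold points by \cite{BKN}.

\subsection{The renormalized volume}

\begin{theo}[Biquard--Hein {\cite[Theorems A and B]{BH}}]\label{BH}
A Ricci-flat ALE $4$-orbifold $N$ with group $\Gamma$ has a chart at infinity in which $g=g_e+h_0+O(r^{-5})$. Here $h_0$ is homogeneous of degree $-4$, harmonic, trace-free and divergence-free, and $h_0(\partial_r,\cdot)=0$. Such tensors form an $SO(4)$-module isomorphic to the space of Weyl tensors. The limit
$$\cV(N)=\lim_{\rho\to\infty}\big(\Vol\{r\leq\rho\}-\omega\rho^4/4\big)$$
exists, and it is negative unless $N=\RR^4/\Gamma$.
\end{theo}

We need a formula for $\cV$ in less special charts.

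\begin{lemma}\label{bracket}
In any chart at infinity of $N$ with $h=g-g_e=O(r^{-7/2})$, set
$$b(\rho)=\Vol\{r\leq\rho\}-\frac\rho3\operatorname{Area}\{r=\rho\}+\frac{\omega\rho^4}{12}.$$
Then $\cV-b(\rho)=O(\rho^{-3})$. This difference depends only on $h$, with Lipschitz constant $O(\rho^{-3})$ for the norm $\sup\sum_{k\leq2}r^{7/2+k}|\partial^kh|$.
\end{lemma}

\begin{proof}
Let $\alpha_1$ and $\alpha_2$ be the spherical means of $h(\partial_r,\partial_r)$ and of the tangential trace of $h$. The mass flux is
$$\mathfrak m(\rho)=\oint_{r=\rho}(\partial_jh_{ij}-\partial_ih_{jj})\nu^i=\omega\rho^2(3\alpha_1-\alpha_2-\rho\alpha_2'),$$
and expanding $b$ gives $b'=\rho\,\mathfrak m/6$ up to terms quadratic in $h$. Since $R=0$, the flux $\mathfrak m(\rho)$ is the integral over $\{r\geq\rho\}$ of quadratic terms. So $b'=O(\rho^{-4})$, with Lipschitz dependence on $h$. In the flat cone, the sphere of radius $\rho$ is critical for $\Vol-\frac\rho3\operatorname{Area}$, so a change of chart changes $b(\rho)$ by $O(\rho^{-3})$. In the chart of Theorem \ref{BH}, the limit of $b$ is $\cV$.
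\end{proof}

\begin{rk}\label{uniform}
If $N$ has a neck on $[1,\infty)$, Proposition \ref{neck} gives $\Rm=O(r^{-15/4})$. The inequality $\Delta|\Rm|^{1/3}\geq-C|\Rm|^{4/3}$ of \cite{BKN} and the barrier $r^{-2}-r^{-5/2}$ improve this to $O(r^{-6})$. So $N$ has a chart with $h=O(r^{-4})$, with constants depending only on $\Gamma$.
\end{rk}

\begin{theo}[\cite{Two}]\label{two}
A Ricci-flat ALE $4$-manifold whose group at infinity has order two is the Eguchi--Hanson space, up to scaling.
\end{theo}

\subsection{The functionals $E$ and $\lam$}

For a complete metric with one end, on which $g-g_e=O(r^{-7/4})$, set
$$E(g)=\lim_{\rho\to\infty}\Big(\int_{r\leq\rho}R-\mathfrak m(\rho)\Big).$$
This does not depend on the chart, and its first variation is $-\int\langle G,\dot g\rangle$; see \cite{DO1,OAI2}. Differentiating $E(cg)=cE(g)$, we get for every vector field $X$ equal to $x^i\partial_i$ near infinity
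\begin{equation}\label{poho}
E(g)=-\int\big\langle G,\,g-\tfrac12\cL_Xg\big\rangle.
\end{equation}
The functional of Deruelle and Ozuch \cite{DO1} can be written as
\begin{equation}\label{lamdef}
\lam(g)=E(g)+\inf_{z\in C_c^\infty}\int\big(4|\nabla z|^2+Rz^2+2Rz\big).
\end{equation}
The last estimate of the following lemma is proved in \cite[Section 2.2]{DO2} near a fixed Ricci-flat metric. We need it with constants that survive bubbling.

\begin{lemma}\label{lamlem}
Assume the Sobolev inequality $\|z\|_4\leq C_S\|\nabla z\|_2$, and assume that $\|\Ric\|_2$ and $\sup_x\int d(x,\cdot)^{-2}|R|$ are small in terms of $C_S$. Then \eqref{lamdef} has a decaying minimizer $z=e^{-f/2}-1$, with $|f|\leq1$ and $\|\nabla z\|_2\lesssim\|R\|_{4/3}$. With $\Ric_f=\Ric+\nabla^2f$, we have
$$D\lam(\dot g)=-\int\langle\Ric_f,\dot g\rangle e^{-f},\qquad\int\langle\Ric_f,\nabla^2f\rangle e^{-f}=0,\qquad\|\Ric\|_2\lesssim\|\Ric_f\|_2.$$
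\end{lemma}

\begin{proof}
The Sobolev inequality bounds the Green function by $Cd^{-2}$ \cite{SC}. So $4\Delta z=R(1+z)$ is solved by a Neumann series, and $z$ is uniformly small. The quadratic part of \eqref{lamdef} is coercive, which gives minimality and the bound on $\nabla z$. The two identities are Perelman's computations, and the decay at infinity justifies the integrations by parts \cite{DO1}.

By the Bochner formula and the Sobolev inequality, $\|\nabla^2u\|_2+\|\nabla u\|_4\lesssim\|\Delta u\|_2$ for decaying $u$. Applied to $z$, this gives $\|\nabla f\|_4\lesssim1$. Since $\Delta e^{-f}=e^{-f}\tr\Ric_f$, applying it to $e^{-f}-1$ gives $\|\nabla^2f\|_2\lesssim\|\Ric_f\|_2$.
\end{proof}

\subsection{A \L ojasiewicz inequality for trees}

A \emph{tree} is a finite rooted tree of Ricci-flat ALE orbifolds $N_a$. The children of a vertex correspond to its singular points, and the group at infinity of a child is the isotropy group of that point. Smooth ALE metrics $g_j$ \emph{converge to the tree} if there are scales $e_a=e_{a,j}$, with $e_{\rm root}=1$ and $e_{\rm child}/e_{\rm parent}\to0$, such that $e_a^{-2}g_j$ converges smoothly to $N_a$ on its regular part, and the manifold is the union of:
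\begin{itemize}
\item one fixed compact piece of the regular part of each $N_a$, where we set $r=e_a$ and $\sigma=1$;
\item one quotient annulus $e_{\rm child}\lesssim r\lesssim e_{\rm parent}$ for each edge, where we set
$\sigma=(e_{\rm child}/r)^{3/4}+(r/e_{\rm parent})^{3/4}$;
\item the end, where we set $\sigma=r^{-7/4}$.
\end{itemize}
On the annuli and on the end we require $g_j-g_e=O(\sigma)$, uniformly in $j$.

\begin{theo}[{\cite[Theorem 2.2]{OAI2}}]\label{tree}
If $g_j$ converges to a tree and $r^2\Ric(g_j)=O(\cM_j\sigma)$ with $\cM_j\to0$, then $E(g_j)=o(\cM_j)$.
\end{theo}

\section{Preliminary estimates on necks}\label{sec2}

Nothing is assumed in this section about the region enclosed by the neck.

\subsection{Weighted estimates}

Let $k$ be either $\Rm$ or $\Ric$. It satisfies $(\partial_t-\Delta)k=\Rm\ast k$, and a Bianchi identity: the second one for $\Rm$, and $\dv G=0$ for $\Ric$.

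\begin{lemma}[Removable singularity]\label{remov}
Let $F$ be a $\Gamma$-invariant solution of the heat equation on $(\RR^4\setminus\{0\})\times(t_1,t_2)$. Assume that it takes values in algebraic curvature tensors or in symmetric $2$-tensors, and satisfies the corresponding flat Bianchi identity. If $|F|\lesssim|x|^{-15/4}$ near $x=0$, locally uniformly in time, then $F$ extends smoothly across $x=0$.
\end{lemma}

\begin{proof}
The tensor $F$ is locally integrable. Cutting off at $|x|=a\to0$, we see that the distribution $(\partial_t-\Delta)F$ vanishes on test functions which are $O(|x|^2)$, and the Bianchi expression on those which are $O(|x|)$. So the former is $P(\partial)\delta_0$, with $P$ a polynomial of degree at most one, and the latter is $c\,\delta_0$. The coefficients are distributions in time.

For symmetric tensors, $c$ is an invariant vector, so $c=0$. Hence $\bar P=P-\frac12(\tr P)g_e$ satisfies $\bar P_{ij}(\xi)\xi_j=0$. This forces its constant part to vanish. Its linear part $\bar P_{ij}^m\xi_m$ is symmetric in $i,j$ and skew in $j,m$, so it vanishes too.

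For curvature tensors, $c$ is a tensor-valued $3$-form with $d(c\,\delta_0)=0$, so $c=0$ and $\xi\wedge P(\xi)=0$. The Ricci contraction of $P$ vanishes by the first case. Contracting, we get $\xi\lrcorner P(\xi)=0$, and hence $|\xi|^2P(\xi)=0$.
\end{proof}

\begin{lemma}\label{local}
There are $\Lambda$ and $C$ such that, in a $\delta$-neck of radius $1$ at time $0$ with $\delta$ small, at any point with $|x|=1$,
$$|\nabla k|(x,0)\leq\frac14\sup_Q\frac{r|\nabla k|}{r^{-15/4}(1+r^2+|t|)^{9/4}}+C\sup_Q|\Rm|\sup_Q|k|,$$
where $Q=\{\Lambda^{-1}\leq r\leq\Lambda\}\times[-\Lambda^2,0]$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\Lambda,C\to\infty$ and $\delta\to0$. Divide $k$ by $|\nabla k|(x,0)$. Then $\sup|\Rm|\sup|k|\to0$. We have $(\partial_t-\Delta)\nabla k=\Rm\ast\nabla k+\nabla\Rm\ast k$, so by interior estimates $\nabla k$ subconverges smoothly to a nonzero solution of the heat equation on $(\RR^4\setminus\{0\})\times(-\infty,0]$. The commutators $\Rm\ast k$ tend to zero, so this limit is $\nabla F$ for some $F$ as in Lemma \ref{remov}, and $F$ is smooth. On $\{r\leq\rho\}\times[-\rho^2,0]$, it differs from a constant by at most $Cr^{-15/4}\rho^{9/2}$, whose mean is at most $C\rho^{3/4}$. The gradient estimate gives $|\nabla F|(x,0)\lesssim\rho^{-1/4}$ for all large $\rho$, a contradiction.
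\end{proof}

Suppose now that the flow has a neck on $[1,L]$ for $|t-t_0|\leq5L^2$, with $L$ large. Put
$$\kappa=L^{-2},\qquad d=(r^2+|t-t_0|)^{1/2},\qquad\mathcal P=\{1\leq r\leq L,\ |t-t_0|\leq L^2\}.$$
The \emph{boundary layer} consists of the points of $\mathcal P$ whose rescaled box $Q$ is not contained in $\mathcal P$. There $r\leq2\Lambda$ or $d\gtrsim L$. We measure the Ricci curvature at the inner end by
\begin{equation}\label{Adef}
\cA(t_0)^2=\int_{|t-t_0|\leq2\kappa^{-4/7}}(1+|t-t_0|)^{-5/4}\int_{\frac12\leq r\leq4\Lambda}|\Ric|^2\,dt.
\end{equation}

\begin{prop}[Decay on a neck]\label{neck}
If $\delta$ is small, the following hold on $\mathcal P$.
\begin{enumerate}
\item Let $w=r^{-15/4}(Ad^{q}+Bd^{7/2})$ with $A,B\geq0$ and $0\leq q\leq\frac72$. If $k=O(w)$ on the boundary layer, then $k=O(w)$.
\item $\Rm=O(r^{-15/4}+\kappa)$ and $r\nabla\Rm=O(r^{-15/4}+\kappa^{5/4}r^{1/2})$.
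\item Where $|t-t_0|\lesssim r^2$, we have $r\nabla\Ric=O\big(\cA(t_0)r^{-5/2}+\kappa r^{-1/4}+\kappa^{5/4}r^{1/2}\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w$ be a positive combination of the weights $r^{-15/4}d^q$ with $0\leq q\leq\frac92$, and let $\cN=\sup_{\mathcal P}r|\nabla k|/w$. If $r|\nabla k|\lesssim w$ on the boundary layer, then Lemma \ref{local} gives
\begin{equation}\label{absorb}
\cN\lesssim1+\sup_{\mathcal P}\ w^{-1}r^2\sup_Q|\Rm|\sup_Q|k|.
\end{equation}
Here we use that $w$ varies on $Q$ by at most a fixed multiple of the weight of Lemma \ref{local}, and that $\frac14$ can be replaced there by any smaller constant. Higher derivatives follow from interior estimates.

(1) Integrating inwards from $r=L$ gives $|k|\lesssim(1+\cN)w$. As $r^2|\Rm|\lesssim\delta$, the last term of \eqref{absorb} is absorbed.

(2) We have $\Rm=O(r^{-2})$, so (1) applies with $w=r^{-15/4}(1+\kappa^{7/8}d^{7/2})$. Varying $t_0$, we get $\Rm=O(r^{-15/4}+\kappa^{7/8}r^{-1/4})$. Now take $w=r^{-15/4}(1+\kappa^{5/4}d^{17/4})$ in \eqref{absorb}. Then $r^2|\Rm|^2\lesssim w$, so $\cN\lesssim1$. Varying $t_0$ gives the bound on $\nabla\Rm$, and integrating gives the bound on $\Rm$.

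(3) Take $w=r^{-15/4}\big(\cA(t_0)d^{5/4}+\kappa d^{7/2}+\kappa^{5/4}d^{17/4}\big)$. On $r\leq2\Lambda$, the first term bounds $\nabla\Ric$ when $|t-t_0|\leq\kappa^{-4/7}$, by interior estimates. At other times the second term is $\gtrsim1$. Where $d\gtrsim L$, we have $w\gtrsim r^{-2}$. Integrating from $r=L$ gives $|\Ric|\lesssim(1+\cN)(w+\kappa)$. By (2),
$$\kappa r^2|\Rm|\lesssim\kappa\,\delta^{1/2}(r^{-7/4}+\kappa r^2)^{1/2}\lesssim\delta^{1/2}w,$$
so the last term of \eqref{absorb} is absorbed again.
\end{proof}

\subsection{An exterior monotonicity formula}

The next result shows that a neck which persists for a long time is almost Ricci-flat. The quantity $P$ in its proof plays the role of $\lam$, with $e^{-f}$ replaced by a weight that vanishes on the enclosed region.

\begin{prop}\label{ext}
Assume in addition that $R\geq-\kappa$. There is a constant $K_0$ such that, at time $t_0$,
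$$r^2|\Ric|\lesssim\kappa^{1/16}+\kappa r^2\qquad\text{for }2K_0\leq r\leq L.$$
\end{prop}

\begin{proof}
Take $t_0=0$, $\rho=\kappa^{-1/4}$ and $T=\rho^{5/2}$. For $r\lesssim\rho$ we have $\Rm=O(r^{-15/4})$, so each time slice has a chart with $g-g_e=O(r^{-7/4})$. Keep the chart of time $0$ on the annulus $r\asymp\rho$. In it, $g(t)-g_e=O(\rho^{-5/4})$ for $|t|\leq T$. Let $X=x^i\partial_i$ there, and let $\chi=\chi(|x|/\rho)$ be a cutoff function equal to $1$ on the inner side.

Put $u=(1-(K_0/r)^{3/2})_+$. On $\RR^4$ we have $\Delta r^{-3/2}=-\frac34r^{-7/2}$. So for $K_0$ large, $(\partial_t+\Delta-R)u$ is a nonnegative measure. Its mass on $\{r\lesssim\rho\}$ is $O(\rho^{1/2})$. Using $R\geq-\rho^{-4}$, we find
\begin{align*}
\frac d{dt}\int\chi uR&=2\int\chi u|\Ric|^2+\int R\,(\partial_t+\Delta-R)(\chi u)\\
&\geq2\int\chi u|\Ric|^2+\int R\Delta\chi-C\rho^{-3}.
\end{align*}
On flat space, a divergence-free symmetric tensor $G$ satisfies
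$$\int\Delta G_{ij}\,x^i\partial_j\chi=\int G_{ij}\big(x^i\partial_j\Delta\chi+2\partial_i\partial_j\chi\big)=-\int\tr G\;\Delta\chi.$$
As $\tr G=-R$, this gives $\frac d{dt}\int G(X,\nabla\chi)=\int R\Delta\chi+O(\rho^{-3})$ along the flow. Therefore
\begin{equation}\label{Pmono}
P(t):=\int\chi uR-\int G(X,\nabla\chi)\qquad\text{satisfies}\qquad P'\geq2\int\chi u|\Ric|^2-C\rho^{-3}.
\end{equation}

Let $X_t$ be the radial field of the chart of time $t$. Then $\nabla X_t-\operatorname{Id}=O(r^{-7/4})$, and $X_t-X=O(\rho^{-1/4})$ where $r\asymp\rho$. The Bianchi identity $\int\langle G,\nabla(\chi uX_t)\rangle=0$ yields
\begin{equation}\label{Pbound}
|P(t)|\lesssim\rho^{-1}+\int_{K_0\leq r\lesssim\rho}|\Ric|\,r^{-3/2}.
\end{equation}
So $P$ is bounded, and by \eqref{Pmono} there are times $t_\pm\in\pm[T/2,T]$ at which $\int\chi u|\Ric|^2\lesssim T^{-1}$. At these times, split the integral in \eqref{Pbound} into three parts. The layer $\{u\leq\rho^{-1/2}\}$ contributes $O(\rho^{-1/2})$, and $\{\chi<1\}$ contributes $O(\rho^{-5/4})$. By the Cauchy--Schwarz inequality, the rest contributes $O((\rho^{1/2}T^{-1}\rho)^{1/2})=O(\rho^{-1/2})$.

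Integrating \eqref{Pmono} from $t_-$ to $t_+$ now gives $\iint\chi u|\Ric|^2\lesssim\rho^{-1/2}=\kappa^{1/8}$. Interior estimates give the result for $r\leq c\rho$. For larger $r$ it follows from Proposition \ref{neck}(2).
\end{proof}

\section{Static bubbles}\label{sec3}

We return to the setting of Definition \ref{degen}. The \emph{future box} of a neck of radius $a$ at time $t$ is $\{\frac12\leq|x|\leq2\}\times[t+a^2,t+2a^2]$.

\begin{defn}
A sequence of times $t_i\in J$ is \emph{quiet} if, for any necks of radii $r_i\to0$ in the chains at the times $t_i$, the infimum of $r_i^2R$ over their future boxes tends to $0$. A sequence of sets $J_i\subset J$ is quiet if every sequence $t_i\in J_i$ is.
\end{defn}

We prove Theorem \ref{law} by induction on $|\Gamma|$, together with the assertion
\begin{equation}\label{star}
\text{every compact interval $J\subset I$ is quiet, and }\ \sup_J\eps_i\lesssim\inf_J\eps_i.
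\end{equation}
From now on we assume \eqref{star} for all groups of order less than $|\Gamma|$.

\subsection{Bubble trees at quiet times}

\begin{lemma}\label{static}
Let $t_i$ be quiet, and let $\eps_i(t_i)\leq r_i\to0$. Based on the neck of radius $\asymp r_i$, the flows $r_i^{-2}g_i(t_i+r_i^2t)$, $t\in\RR$, subconverge to the static flow on a Ricci-flat ALE orbifold $N$ with group $\Gamma$. If $r_i/\eps_i(t_i)\to\infty$, then $N$ is the flat cone. If $r_i=\eps_i(t_i)$, then $N$ is not flat, and $\eps_i(t)\gtrsim r_i$ for $|t-t_i|\lesssim r_i^2$.
\end{lemma}

\begin{proof}
Fix a large $A$, and let $(x_i,s_i)$ minimize $R$ on the future box of the neck of radius $\asymp Ar_i$. For the conjugate heat kernel based there,
$$R(x_i,s_i)=\int R\,d\nu_s+2\int_s^{s_i}\!\!\int|\Ric|^2d\nu_t\,dt.$$
Since $R\geq-C$, Theorem \ref{bamler}(2) applies after rescaling. The limit is static up to a time $\asymp A^2$, and $A$ is arbitrary. The necks of the chain have bounded geometry and are connected to the base point, so they converge to a chain in the regular part of $N$. It forms an end, which is ALE by Proposition \ref{neck}(2) with $L\to\infty$. There is no other end, by the splitting theorem.

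If the chain in $N$ continues down to radius $0$, the same estimate shows that $N$ is flat. If $r_i=\eps_i(t_i)$ and $N$ were the flat cone, the chain in $M_i$ could be continued, against the definition of $\eps_i$. If finally $\eps_i(t_i')/r_i\to0$ with $|t_i'-t_i|\lesssim r_i^2$, then $N$ would have a chain down to radius $0$, and so be flat.
\end{proof}

We write $\{r\leq\rho\}$ for the whole region enclosed by the neck at radius $\rho$.

\begin{lemma}\label{treelem}
Let $t_i$ be quiet, and rescale so that $\eps_i(t_i)=1$. For fixed large $\rho$, along a subsequence, the region $\{r\leq\rho\}$ at time $t_i$ is compact and converges to the corresponding part of a tree with root $N$. On it:
\begin{enumerate}
\item $\int|\Ric|^2\to0$ and $\sup_x\int d(x,\cdot)^{-2}|R|\to0$;
\item $r^2\Ric=O(\cM_i\sigma)$, whenever $\cM_i^2$ bounds the means of $\int_{r\leq2\rho}|\Ric|^2$ over all the intervals $[t_i-a,t_i+a]$ with $a\leq1$.
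\end{enumerate}
\end{lemma}

\begin{proof}
As $N$ is not flat, its isotropy groups have order less than $|\Gamma|$, by the Bishop--Gromov inequality. The rescaled flows degenerate to each singular point of $N$ in the sense of Definition \ref{degen}. So \eqref{star} holds there, and Lemma \ref{static} produces a child. The orders decrease, so repeating this gives a finite tree.

By \eqref{star}, an annulus joining a child of scale $e'$ to a parent of scale $e$ is a neck for $|t-t_i|\lesssim e^2$. By Proposition \ref{neck}(2), $r^2\Rm=O((e'/r)^{7/4}+(r/e)^2)$ on it, and Lemma \ref{chart} gives the required chart. This bound is summable over dyadic radii, and the vertices are Ricci-flat. So $\sum_j\sup_{r\asymp2^{-j}}r^2|\Ric|\to0$, which gives (1).

On the compact pieces, (2) follows from interior estimates. On an annulus they give $\Ric=O(\cM_ir^{-3}d)$, where $d^2=r^2+|t-t_i|$. So Proposition \ref{neck}(1) applies with $w=\cM_ir^{-15/4}(e'^{3/4}d+e^{-7/4}d^{7/2})$, and (2) follows at $t=t_i$.
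\end{proof}

\subsection{The size of the bubble}\label{sec-v}

Let $J_i$ be quiet. A \emph{model} is a limit $N$ obtained in Lemma \ref{static} with $t_i\in J_i$ and $r_i=\eps_i(t_i)$. We compare models and rescaled time slices through their exteriors $\{r\geq1\}$, in the pointed smooth topology, together with the volume they enclose. The models form a compact set by a diagonal argument, and $\cV$ is continuous on this set by Lemma \ref{bracket} and Remark \ref{uniform}. For $t\in J_i$ we set
$$v_i(t)=-\eps_i(t)^4\,\cV(N),$$
where $N$ is a model closest to the slice rescaled by $\eps_i(t)$. Other choices change $v_i$ by a factor $1+o(1)$. By Theorem \ref{BH} and Lemmata \ref{static} and \ref{treelem}, uniformly on $J_i$,
\begin{equation}\label{vfacts}
v_i\asymp\eps_i^4,\qquad\text{and}\qquad\frac{v_i(t')}{v_i(t)}\to1\quad\text{if }|t'-t|\lesssim\eps_i(t)^2.
\end{equation}

\section{Evolution of the renormalized volume}\label{sec4}

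The purpose of this section is to prove the following.

\begin{prop}\label{twosided}
If \eqref{star} holds for the given sequence of flows, then so does Theorem \ref{law}(2).
\end{prop}

We work on a compact interval slightly larger than $J$, which we shrink finitely many times. Let $\kappa=\sup\eps_i^2$ on it, rescale the flow by $\kappa^{-1}$, and drop the index $i$. We write $t$ for the new time and $s=\kappa t$ for the original one. The bubble now has size $\asymp1$, the time interval has length $\asymp\kappa^{-1}$, and the flow has a neck on $[1,r_0\kappa^{-1/2}]$.

Fix a large constant $K\geq4\Lambda$, and set $\cD(t)=\int_{r\leq K}|\Ric|^2$. By Lemma \ref{treelem}, $\cD$ and $\cA$ tend to $0$ uniformly.

\subsection{Closing the neck}

In this subsection and the next, we rescale once more so that the radius $K$ becomes $1$, and constants do not depend on $K$. Set $\kappa'=K^2\kappa$ and $m(t)=K^{-1/2}\cA(t)+\kappa'$.

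\begin{lemma}\label{closing}
For each $t$, there are a chart of the neck, an algebraic curvature tensor $\cR(t)$, and a metric $g^\flat$ on an end $\{r\geq1\}$, identified with the neck for $r\leq m^{-2/7}$, such that
$$g^\flat-g_e=O(r^{-7/4}),\qquad\Ric(g^\flat)=O(mr^{-15/4}),\qquad g(t)-g^\flat=H+O(mr^{7/4}).$$
Here $m=m(t)$ and $H_{ij}=-\frac13\cR_{ikjl}x^kx^l$, and the first estimate refers to a chart of the end. Up to an orthogonal map, $\cR(t)=\kappa'(\Rm(p,s)+o(1))$.

If $|t-t'|\leq3$, the two ends differ by $O((m(t)+m(t'))r^{-7/4})$, after a diffeomorphism which is the identity of the neck for $r\leq4$.
\end{lemma}

\begin{proof}
Take a chart with $g-g_e=O(r^{-7/4}+\kappa'r^2)$. For $r\lesssim\kappa'^{-2/7}$, Proposition \ref{neck} gives $r\nabla\Rm=O(r^{-15/4})$ and $r\nabla\Ric=O(mr^{-1/4})$. Let $\cR$ be the mean of the components of $\Rm$ over the sphere $r=\kappa'^{-2/7}$. Integrating Proposition \ref{neck}(2) outwards, up to a small fixed radius of the orbifold, gives the assertion on $\cR$. Integrating inwards gives
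$$\Rm=\cR+O(r^{-15/4}),\qquad\Ric=\Ric(\cR)+O(mr^{-1/4}).$$
The linearized curvature of $H$ is $\cR$. So $\bar g=g-H$ has curvature $O(r^{-15/4})$ and Ricci curvature $O(mr^{-1/4})$ in this range. By Lemma \ref{chart}, it has a chart with $\bar g-g_e=O(r^{-7/4})$. Lemma \ref{ends}(1) now provides $g^\flat$.

For the last assertion, let $m=m(t)+m(t')$ and $\varrho=m^{-2/7}$. On $r\leq\varrho$ we have $g(t)-g(t')=O(m)$. The two charts of the neck differ there by one orthogonal map, up to a relative error $O(r^{-7/4}+\kappa'\varrho^2)=O(r^{-1/4})$. Comparing curvatures at $r=\varrho$, the two tensors $\cR$ correspond under this map up to $O(m\varrho^{-1/4})$. So the two tensors $H$, the two metrics $\bar g$ and the two ends differ by $O(mr^{7/4})$ on $r\leq\varrho$. Near $r=\varrho$ this is $O(\varrho^{-7/4})$, so the identification of the ends can be continued to infinity by an orthogonal map, with error $O(r^{-7/4})$. Lemma \ref{ends}(2) concludes.
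\end{proof}

\subsection{A priori $L^2$ estimate}

\begin{lemma}\label{energy}
On every compact subinterval, $\int\cD\,dt\leq C_K\kappa$.
\end{lemma}

\begin{proof}
Choose $t_j\in[2j,2j+1]$ at which $\cD$ and $m^2$ are at most three times their means over that interval. Write $m_j=m(t_j)$, and let $g_j^\flat$ be the end built at time $t_j$. For $t\in[t_j,t_{j+1}]$, set
$$\tilde g_j(t)=\chi g(t)+(1-\chi)g_j^\flat,$$
where $\chi$ is time-independent, equal to $1$ on $\{r\leq2\}$ and to $0$ for $r\geq3$. By Proposition \ref{neck}(3), both $\Ric(\tilde g_j)$ and $\chi\Ric(g)$ are $O(m_jr^{-15/4})$ for $r\geq1$.

The entropy bound gives $\|z\|_4^2\lesssim\int\big(|\nabla z|^2+(|R|+\kappa')z^2\big)$ on $M_i$; see \cite{Ye}. With Lemma \ref{treelem}(1) and the Hardy inequality on the end, we obtain a uniform Sobolev inequality for $\tilde g_j(t)$. So Lemma \ref{lamlem} applies, and
$$\frac d{dt}\lam(\tilde g_j)=2\int\langle\Ric_f(\tilde g_j),\chi\Ric(g)\rangle e^{-f}\geq c\|\Ric_f\|_2^2-Cm_j\|\Ric_f\|_2\geq c'\cD-Cm_j^2.$$

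At time $t_{j+1}$, let $m=m_j+m_{j+1}$. By Lemma \ref{closing}, $\tilde g_j$ and $\tilde g_{j+1}$ agree on $\{r\leq1\}$ and differ elsewhere by $O(mr^{-7/4})$, up to a diffeomorphism. By the first variation formula, their values of $E$ differ by $O(m^2)$. Their scalar curvatures differ by $O(m)$ in $L^{4/3}\cap L^2$, and $\|R\|_{4/3}\lesssim\sqrt\cD+m$. So the infima in \eqref{lamdef} differ by $O(m(\sqrt\cD+m))$. With $\lambda_j=\lam(\tilde g_j(t_j))$, we have shown the first of the inequalities
\begin{equation}\label{step}
\begin{split}
\lambda_{j+1}-\lambda_j&\geq c\int_{t_j}^{t_{j+1}}\cD\,dt-Cm^2-Cm\sqrt{\cD(t_{j+1})},\\
|\lambda_j|&\lesssim\sqrt{\cD(t_j)}+m_j.
\end{split}
\end{equation}
The second follows from \eqref{lamdef} and \eqref{poho}, with $X$ supported in $\{r\geq1\}$.

Let $\psi=\phi(s)^6$, where $\phi$ is a cutoff function of the original time. At any two times coupled by \eqref{Adef}, we have $\psi(t)\lesssim\psi(t')+\kappa^{18/7}$. The kernel in \eqref{Adef} is integrable, so $\int\psi m^2\lesssim K^{-1}\int\psi\cD+\kappa'$. Multiply the first line of \eqref{step} by $\psi(t_j)$ and sum by parts. There are $O(1/\kappa')$ terms, and $|\psi(t_{j+1})-\psi(t_j)|\lesssim\kappa'\psi(t_j)^{1/2}+\kappa'^6$. By Young's inequality, for every $\eta>0$,
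$$c\int\psi\cD\leq(\eta+C_\eta K^{-1})\int\psi\cD+C_\eta\kappa'.$$
Choose $\eta$ small, and then $K$ large.
\end{proof}

\subsection{Proof of Proposition \ref{twosided}}

From now on $K$ is fixed, and we go back to the units in which the bubble has size $\asymp1$. Let $\cM(t)$ be $\kappa$ plus the square root of the Hardy--Littlewood maximal function of $\cD$. Then $\cA\lesssim\cM$, and $\cM\to0$ uniformly. By Lemma \ref{energy} and the weak $L^1$ maximal inequality,
\begin{equation}\label{Mbound}
\cM/\kappa\ \text{ is bounded in }L^{3/2}(ds).
\end{equation}
We write $R_p=R(p,s)$.

\begin{claim}\label{scal}
For every fixed $\rho_0$, we have $\iint_{r\leq\rho_0}|R-\kappa R_p|\,dt\to0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{scal}]
Fix $\rho\gg\rho_0$, and cut the time interval into windows of length $T=\rho^{9/2}$. By Lemma \ref{energy}, $\int(\sqrt\cD+\cA)dt\lesssim1$. So we can place the starting times $t_j$ in such a way that $\sum_j(\sqrt\cD+\cA)(t_j)\lesssim1/T$. Also, the suprema of $\cA^2$ over the windows have sum $O(\kappa)$. By Proposition \ref{neck}(3),
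$$|R-\kappa R_p|\lesssim\cA r^{-5/2}+\kappa r^{-1/4}+o(\kappa)\qquad\text{for }1\leq r\leq2\rho.$$

On one window, freeze $R_p$ and the domain $\{r\leq\rho\}$. Write $R-\kappa R_p=z_1+z_2+z_3$, where $z_1$ carries the lateral boundary values, $z_2$ the initial values, and $z_3$ the source $2|\Ric|^2$ of the heat equation. We sum their contributions over the windows.

By the maximum principle and the Cauchy--Schwarz inequality, $z_1$ contributes $O(\rho^{-5/2}T^{1/2}+\rho^{-1/4})+o(1)$. By the Sobolev inequality,
$$\|z_2\|_2\lesssim e^{-c(t-t_j)/\rho^2}\big((\sqrt\cD+\cA)(t_j)+\kappa\rho^2\big),$$
so $z_2$ contributes $O(\rho^4/T)$. Finally $z_3\geq0$ and $\frac d{dt}\int z_3\leq2\int_{r\leq\rho}|\Ric|^2+C\kappa\int z_3$, so $z_3$ contributes at most $C_\rho\kappa$. The total is $O(\rho^{-1/4})+o(1)$, and $\rho$ is arbitrary.
\end{proof}

\subsubsection*{The limiting path of ends}

On the neck, $\Ric=O(\cM)$. By \eqref{Mbound}, the metric on the neck and the volume it encloses are equicontinuous in $s$. So on each sufficiently short interval of $s$, they subconverge uniformly to a path $g(s)$ of Ricci-flat metrics on a fixed end, with an enclosed volume. Each $g(s)$ is the end of a rescaled model $N(s)$, and $\kappa^{-2}v_i\to-\cV(s)$ uniformly, where $\cV(s)=\cV(N(s))\asymp-1$.

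Let $k$ and $\bar\cM$ be weak limits of $\Ric/\kappa$ and $\cM/\kappa$. Then $\partial_sg=-2k$. Passing to the limit in $\kappa\,\partial_s\Ric=\Delta_L\Ric$, and using Claim \ref{scal} and Proposition \ref{neck}(3), we get for almost every $s$
$$\Delta_Lk=0,\qquad\tr k=R_p,\qquad\dv k=0,\qquad k=O(\bar\cM),\qquad r\nabla k=O(\bar\cM r^{-1/4}).$$
Claim \ref{scal} also shows that the volume enclosed by a fixed hypersurface satisfies $\partial_s\Vol=-R_p\Vol$.

In a chart of Remark \ref{uniform}, $\Delta_{g_e}k=O(\bar\cM r^{-6})$. So $k$ is the sum of a constant, of harmonic terms of degrees $-2$ and $-3$, and of $O(\bar\cM r^{-7/2})$. The two harmonic terms satisfy the flat Bianchi identity, so they vanish by Lemma \ref{remov}. Hence $\nabla k=O(\bar\cM r^{-9/2})$.

Fix $s_0$, and a chart $x$ of Theorem \ref{BH} for $N(s_0)$. Integrating the variation of the Christoffel symbols, we get in this chart
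$$g(s)=c(s)+O(r^{-7/2}),\qquad k=A(s)+\hat k,\qquad\hat k=O(\bar\cM r^{-7/2}),$$
with constant tensors $c(s)$ and $A(s)=-\frac12c'(s)$. We apply Lemma \ref{bracket} in the chart $c(s)^{1/2}x$. It shows that $\cV$ is absolutely continuous. It also shows that, at a Lebesgue point $s_0$ of $k$ and $\bar\cM$, the derivative $\cV'(s_0)$ is that of $b(\rho)$ up to $O(\rho^{-3})$.

At $s_0$, the coordinate spheres move with velocity $Y=Ax$, and the components of the metric vary by $-2\hat k+\cL_Y(g-g_e)$. By Schur's lemma, every $SO(4)$-invariant bilinear form in $h_0$ and $A$ vanishes. Therefore, up to errors $O(\rho^{-1})$,
$$\oint_{r=\rho}\langle Y,\nu\rangle=\frac{R_p\omega\rho^4}4,\qquad\rho\oint_{r=\rho}\tr_{g_e}\hat k=0,\qquad\Vol\{r\leq\rho\}=\frac{\omega\rho^4}4+\cV.$$
Setting $n_\rho=\rho\oint_{r=\rho}\hat k(\nu,\nu)$ and differentiating $b(\rho)$, we obtain
\begin{equation}\label{Vprime}
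\cV'=-R_p\cV-\tfrac13n_\rho+O(\rho^{-1}).
\end{equation}

\subsubsection*{The Pohozaev identity}

It remains to compute $n_\rho$. Let $\chi$ be a radial cutoff function, equal to $1$ near $\{r\leq1\}$ and to $0$ for $r\geq2$. Let $G'$ be the linearization of $G$ at $g_e$. For a curvature tensor $\cR$, with $H$ as in Lemma \ref{closing}, set
$$\Omega(\cR)=2\int_{r\geq1}\langle G'(\chi H),h_0\rangle.$$
By Schur's lemma, this depends only on the Weyl part of $\cR$. If $\cR$ is a Weyl tensor, then $\chi H$ is trace-free and divergence-free, so $G'(\chi H)=-\frac12\Delta(\chi H)$. Green's formula then gives
\begin{equation}\label{Omega}
\Omega(\cR)=6\oint_{\Sp^3/\Gamma}\langle H,h_0\rangle.
\end{equation}

Fix a large $\rho$. For $s$ close to $s_0$ and $i$ large, $x$ is a chart on the annulus $r\asymp\rho$ of $M_i$, in which $g=g_e+h_0+O(\rho^{-5})$. Let $X=x^i\partial_i$, and express $\cR(t)$ in this chart.

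\begin{claim}\label{pohoclaim}
For such $s$ and $i$, with a constant independent of $\rho$,
$$\int_{r\leq\rho}R+\oint_{r=\rho}G(X,\nu)=\Omega(\cR(t))+O(\rho^{-1/4}\cM(t)).$$
\end{claim}

\begin{proof}[Proof of Claim \ref{pohoclaim}]
Let $\tilde g=g^\flat+\chi_\rho(g-g^\flat)$, where $\chi_\rho=\chi(\cdot/\rho)$. By Lemmata \ref{treelem} and \ref{closing}, along any sequence of times, $\tilde g$ subconverges to a tree, with $r^2\Ric=O(\cM\sigma)$. By Theorem \ref{tree}, $E(\tilde g)=o(\cM)$ uniformly in time, for fixed $\rho$.

On $2\rho\leq r\leq4\rho$, interpolate between $X$ and the radial field of the chart of $g^\flat$. By \eqref{poho} and the divergence theorem,
$$E(\tilde g)=\int_{r\leq\rho}R+\oint_{r=\rho}G(X,\nu)-\int_{r\geq\rho}\big\langle G(\tilde g),\tilde g-\tfrac12\cL_X\tilde g\big\rangle.$$
For $r\geq2\rho$, the last integrand is $O(\cM r^{-11/2})$, which contributes $O(\cM\rho^{-3/2})$. For $\rho\leq r\leq2\rho$,
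$$G(\tilde g)=G'(\chi_\rho H)+O(\cM\rho^{-1/4}),\qquad\tilde g-\tfrac12\cL_X\tilde g=2h_0+O(\rho^{-5}).$$
The integral defining $\Omega$ is invariant under scaling, and the claim follows.
\end{proof}

Divide Claim \ref{pohoclaim} by $\kappa$ and average it over a short interval around $s_0$. Let $i\to\infty$, and then shrink the interval. By Claim \ref{scal}, the left-hand side becomes
$$R_p\Vol\{r\leq\rho\}+\oint_{r=\rho}\big(k-\tfrac12R_pg\big)(X,\nu)=R_p\cV+n_\rho+O(\rho^{-1}).$$
We eliminate $n_\rho$ with \eqref{Vprime} and let $\rho\to\infty$. This gives
$$\frac d{ds}\log|\cV|=-\frac23R_p+\beta,\qquad\beta=\frac{\bar\Omega}{3|\cV|},$$
where $\bar\Omega$ lies between the extreme values of $\Omega$ on the $O(4)$-orbit of $W(p,s_0)$. The tensor $h_0$ is bounded by Remark \ref{uniform}, so $|\beta|\leq C|W|$. This proves \eqref{eq-law}.

If $|\Gamma|=2$, then $N(s_0)$ is smooth, so it is Eguchi--Hanson by Theorem \ref{two}:
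$$g=\frac{d\varrho^2}{1-a^4\varrho^{-4}}+\varrho^2\big((1-a^4\varrho^{-4})\sigma_1^2+\sigma_2^2+\sigma_3^2\big),$$
where $(\sigma_j)$ is the standard orthonormal coframe of $\Sp^3$. In the radius $r=\varrho-a^4/(6\varrho^3)$, we find
$$h_0=a^4r^{-2}\big(\tfrac13g_{\Sp^3}-\sigma_1^2\big),\qquad\cV=-\frac{\omega a^4}{12}.$$
Let $I_1$ be the complex structure with $\sigma_1$ dual to $I_1x$, and let $\zeta$ be its K\"ahler form, normalized to unit length. For a Weyl tensor $W$, the mean sectional curvature of the planes $x\wedge I_1x$ is $\frac12\langle W\zeta,\zeta\rangle$. By \eqref{Omega}, $\Omega(W)=\omega a^4\langle W\zeta,\zeta\rangle$. So $\Omega(W)/(3|\cV|)=4\langle W\zeta,\zeta\rangle$, which ends the proof of Proposition \ref{twosided}.\qed

\begin{rk}
On a K\"ahler surface, the K\"ahler form is an eigenvector of $W$ with eigenvalue $R/6$. When $\zeta$ is in this direction, the rate in \eqref{eq-law} is zero. This agrees with the fact that a $(-2)$-curve keeps its area along the K\"ahler--Ricci flow.
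\end{rk}

\section{Instability of orbifold singularity models}\label{sec5}

\subsection{Proof of Theorem \ref{law}}

We return to the original units. By Lemmata \ref{static} and \ref{treelem} and Proposition \ref{twosided}, it suffices to prove \eqref{star}.

\begin{lemma}\label{harnack}
Let $J_i\subset J$ be a quiet sequence of intervals, and let $d(t)$ be the distance from $t$ to $\partial J_i$. There is $c>0$ such that, for large $i$ and all $t\in J_i$, the oscillation of $\log v_i$ on $[t-cd(t),t+cd(t)]$ is at most $1$. If $|J_i|\to0$, this oscillation tends to $0$ uniformly.
\end{lemma}

\begin{proof}
We begin with an observation. Suppose that $\ell_i\to0$, and that $\log v_i$ has bounded oscillation on $[t_i-2\ell_i,t_i+2\ell_i]\subset J_i$. Then its oscillation on $[t_i-\ell_i,t_i+\ell_i]$ tends to $0$. If $\ell_i\lesssim\eps_i(t_i)^2$, this is \eqref{vfacts}. If $\eps_i(t_i)^2/\ell_i\to0$, then by Lemma \ref{static} the flows rescaled by $\ell_i^{-1}$ degenerate to the tip of the flat cone, and Proposition \ref{twosided} applies with $\Rm(p,s)=0$.

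Let $\ell(t)$ be the supremum of those $\ell\leq d(t)$ for which the oscillation on $[t-\ell,t+\ell]$ is at most $1$. By \eqref{vfacts}, $\inf\ell/d>0$ for each large $i$. Suppose that this infimum tends to $0$, and let $t_i$ attain it up to a factor $2$. Then $\ell(t)\geq\ell(t_i)/4$ for $|t-t_i|\leq d(t_i)/2$. So the observation applies with $\ell_i=2\ell(t_i)$, which contradicts the definition of $\ell(t_i)$. This proves the first assertion. The second follows from the observation, after halving $c$.
\end{proof}

\begin{prop}\label{allquiet}
Every sequence $t_i\in J$ is quiet.
\end{prop}

\begin{proof}
Let $S(\ell)=\sup_{|t-t_i|\leq\ell}\eps_i(t)$. Fix a small $\ell_0$, and let $\ell_i$ be the largest dyadic number $\ell\leq\ell_0$ with $S(\ell)>\ell^{3/4}$. Then $\ell_i\to0$, and $S(\ell)\lesssim\ell^{3/4}$ for $\ell_i\leq\ell\leq\ell_0/2$. There is a time $t_i'$ with $|t_i'-t_i|\leq\ell_i$ and $\eps_i(t_i')>\ell_i^{3/4}$.

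Let $|t-t_i|\leq2\ell_i$, and let $\ell\geq\ell_i$ be small. The flow has a neck on $[C\ell^{3/4},\ell^{1/2}]$ at all times within $10\ell$ of $t$. Proposition \ref{ext}, with $\kappa\asymp\ell^{1/2}$, gives $r^2|R|\lesssim\ell^{1/32}$ on the future box of radius $r\asymp\ell^{3/4}$. This takes care of all the radii $r\geq C\ell_i^{3/4}$.

For smaller radii, we use that $R+C$ is a positive supersolution of the heat equation. Its infimum on the future box of one neck of a chain is therefore at most $2^{C_1}$ times its infimum on the future box of the next larger neck. So on the future box of radius $r\in[\eps_i(t),C\ell_i^{3/4}]$,
$$\inf r^2R\lesssim(\ell_i^{3/4}/r)^{C_1}\ell_i^{1/32}.$$
With $\gamma=1/(64C_1)$, it follows that the sets
$$\{t\,:\,|t-t_i|\leq2\ell_i,\ \eps_i(t)\geq\ell_i^{3/4+\gamma}\}$$
are quiet. Let $J_i$ be the connected component containing $t_i'$.

Any time in $J_i$ is joined to $t_i'$ by $O(|\log\ell_i|)$ intervals, each of which is either as in Lemma \ref{harnack} or of length at most $\inf_{J_i}\eps_i^2$. So $\log v_i$ oscillates by $o(|\log\ell_i|)$ on $J_i$, and hence $\eps_i\geq\ell_i^{3/4+\gamma/2}$ on $J_i$. By the last assertion of Lemma \ref{static}, $J_i$ can then have no endpoint in $(t_i-2\ell_i,t_i+2\ell_i)$. So $t_i\in J_i$, and the sequence $t_i$ is quiet.
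\end{proof}

We apply Lemma \ref{harnack} to a fixed interval slightly larger than $J$. Together with \eqref{vfacts}, it gives $\sup_J\eps_i\lesssim\inf_J\eps_i$. This proves \eqref{star}, and completes both the induction and the proof of Theorem \ref{law}.\qed

\subsection{Proof of Theorem \ref{obst}}

Let $\alpha=\frac23R(p)$ in case (1), and $\alpha=\frac23R(p)-4\lambda_{\min}(W(p))$ in case (2). We must show that $\alpha\geq2$.

Let $\tau_k=2^{-k}$. The flows $\tau_k^{-1}g(T+\tau_kt)$ satisfy the entropy bound by \cite{Per}, and they converge to the flow of $X$, smoothly on its regular part. The identifications with $X$ at two consecutive scales differ by a map close to an isometry preserving $f$. The orbit of $p$ under such isometries is finite, since $f$ is proper. So we can follow one neck up to time $T$, and at each scale it surrounds a point of this orbit. Let $v(t)$ be the corresponding function of Section \ref{sec-v}, in the units of $g(t)$.

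The curvature of the soliton flow at $p$ is $|t|^{-1}\Rm(p)$. By Theorem \ref{law} on $[-1,-\frac12]$,
$$v(T-\tau_{k+1})\geq(1-o(1))\,2^{-\alpha}\,v(T-\tau_k).$$
Hence $v(T-\tau_k)\geq\tau_k^{\alpha+o(1)}$. On the other hand, $v(T-\tau_k)\asymp\eps(T-\tau_k)^4=o(\tau_k^2)$. So $\alpha\geq2$.\qed

\subsection{Proof of Theorem \ref{main}}

On $\Sp^4$ and $\Sp^3\times\RR$ we have $W=0$, with $R=2$ and $R=\frac32$ respectively. On $\Sp^2\times\RR^2$ we have $R=1$ and $\lambda_{\min}(W)=-\frac1{12}$. So Theorem \ref{obst} gives (2) and (3). It also gives (1), once we know that a singular spherical tangent flow $X$ is the only tangent flow at its point.

The set $\mathcal T$ of tangent flows at the point is the limit set of a continuous precompact path for the $\mathbb F$-topology, so it is connected. It contains only finitely many spherical orbifolds, because the entropy bounds the order of the group. It is therefore enough to show that every $X'\in\mathcal T$ close to $X$ is spherical.

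When the flow at scale $\tau$ is close to $X$, let $\bar\eps(\tau)$ be the maximum of $\tau^{-1/2}\eps(T-\tau)$ over the singular points of $X$. Along any sequence of scales at which the flow converges to $X$, Theorem \ref{law} gives $v(T-b\tau)/v(T-\tau)\to b^{4/3}$ for each fixed $b$. The constants in $v\asymp\eps^4$ do not depend on the sequence, since sequences can be merged. So there is $b>1$ such that
$$\bar\eps(b\tau)\leq\tfrac12\bar\eps(\tau)$$
whenever $\tau$ is small and the flow at scale $\tau$ is close enough to $X$.

Let $X'$ be close to $X$, and suppose that it is the limit at the scales $\tau_i$. As $X'$ is a soliton, it is also the limit at the scales $b^n\tau_i$, for each fixed $n$. Hence $\bar\eps(b^n\tau_i)\leq2^{-n}\bar\eps(\tau_i)$ for large $i$. Letting $n\to\infty$ slowly, we see that in $X'$ the necks near the singular points of $X$ continue down to radius $0$. So they close up at orbifold points with the same groups as in $X$.

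On these necks, $|\nabla\Rm|\lesssim r^{-1/2}$ by Proposition \ref{neck}(2), uniformly in $X'$. Away from them, $X'$ is smoothly close to $X$. So $X'$ has positive curvature operator and, like $X$, it is covered by a closed manifold. This cover is a shrinking soliton, so it is round by Hamilton's theorem \cite{Ham}.\qed

\appendix

\section{Charts and almost Ricci-flat ends}

\begin{proof}[Proof of Lemma \ref{chart}]
Rescale one annulus to unit size, and pass to its simply connected cover. Since the curvature is $O(e)$, there is an orthonormal coframe which is parallel up to $O(e)$. Integrating it gives coordinates with $g-g_e=O(e)$. In these, the deck group acts by Euclidean isometries up to $O(e)$, and averaging makes the coordinates equivariant. A transition map between two such charts is an isometry of the cone up to $O(e)$, and isometries of the cone are linear. We compose the charts successively with these isometries, and patch them by a partition of unity.
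\end{proof}

In the next lemma, all metrics are $\Gamma$-invariant and uniformly equivalent to $g_e$, and $m$ is small. We set $\varrho=m^{-2/7}$ and $w_b=\min(mr^b,r^{-7/4})$. A metric on $\{r\geq1\}$ is an \emph{$m$-end} if $g-g_e=O(r^{-7/4})$ and $\Ric=O(mr^{-15/4})$.

\begin{lemma}\label{ends}\leavevmode
\begin{enumerate}
\item Let $\bar g$ be a metric on $\{1\leq r\leq2\varrho\}$ with $\bar g-g_e=O(r^{-7/4})$ and $\Ric=O(mr^{-1/4})$. There is an $m$-end $g^\flat$ with $g^\flat-\bar g=O(mr^{7/4})$ for $r\leq\varrho$.
\item If two $m$-ends satisfy $g_2-g_1=O(w_{7/4})$, there is a diffeomorphism $\psi$, equal to the identity for $r\leq4$, with $\psi^*g_2-g_1=O(mr^{-7/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $g_e$, the linearized Ricci curvature is given by $2\Ric'(h)=-\Delta h+\cL_{Bh}g_e$, where $Bh=\dv h-\frac12\nabla\tr h$. Let $\Delta^{-1}$ be the Newtonian potential on $\RR^4$, and let $\eta$ be a cutoff function, equal to $0$ near $r=1$ and to $1$ for $r\geq2$.

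Let $S$ be supported in $\{r\geq1\}$, with $r^2S=O(w_b)$ and $|b|\leq\frac74$. Split it into pieces $S_j$ supported where $r\asymp2^j$. The first-order Taylor polynomial of $\Delta^{-1}S_j$ at $0$ is $\cL_{Y_j}g_e$, for an invariant polynomial field $Y_j$ of degree at most two. With $\chi_j$ a cutoff function of the ball of radius $2^j$, set
$$\mathcal GS=\sum_j\big(\Delta^{-1}S_j-\cL_{\chi_jY_j}g_e\big).$$
The $j$-th term is $O\big(w_b(2^j)\min(r/2^j,2^j/r)^2\big)$. As $\frac74<2$, we get $\mathcal GS=O(w_b)$. Likewise, an invariant vector field $Z$ supported in $\{r\geq1\}$ with $r^3Z=O(w_b)$ has pieces of mean zero, and hence $r^2\nabla\Delta^{-1}Z=O(w_b)$.

Both parts are proved in three steps, in which $b$ runs through $\frac74,\frac12,-\frac12,-\frac74$. We write $b'$ for the successor of $b$, so that $b'\geq\max(b,0)-\frac74$.

(1) Cut $\bar g$ off to $g_e$ on $\varrho\leq r\leq2\varrho$. The resulting metric satisfies $r^2\Ric=O(w_{7/4})$. Given $g$ with $r^2\Ric=O(w_b)$, let $S=\eta\Ric(g)$. By the Bianchi identity, $r^3BS=O(r^{-7/4}w_b)=O(w_{b'})$. Since
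$$\Ric'(2\mathcal GS)=-S+\cL_{\Delta^{-1}BS}\,g_e,$$
the metric $g+2\mathcal GS$ satisfies $r^2\Ric=O(w_{b'})$. After three steps we obtain an $m$-end.

(2) Suppose that $g_2-g_1=O(w_b)$, and let $h=\eta(g_2-g_1)$. Then $r^2\Ric'(h)=O(w_{b'})$. Since $h$ decays, $h=-2\Delta^{-1}\Ric'(h)+\cL_{\Delta^{-1}Bh}\,g_e$. Hence
$$h=\cL_Zg_e+O(w_{b'})$$
for an invariant field $Z$ on $\RR^4$, which we normalize so that $\nabla Z(0)$ is symmetric. The second derivatives of $Z$ are linear combinations of the first derivatives of $\cL_Zg_e$. So $\nabla Z$ is small, and it is $O(mr^{\max(b,0)})$. Cut $Z$ off near $\{r\leq4\}$, at a cost $O(m)$ on a bounded set, and let $\psi$ be the time-one flow of $-Z$. The nonlinear terms are $O(r^{-7/4}\min(mr^{\max(b,0)},1))$, so $\psi^*g_2-g_1=O(w_{b'})$. The metric $\psi^*g_2$ is again an $m$-end, and three steps conclude.
\end{proof}

\end{document}
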